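# On the divisible homotopy of the $E(n)$-local sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the homotopy groups of the $E(n)$-local sphere up to torsion of bounded exponent, at every height $n$ and every prime $p$. They contain exactly $3^{n-1}$ copies of $\mathbb Q_p/\mathbb Z_p$. This confirms a prediction that Hovey derived in the 1990s from the chromatic splitting conjecture, although that conjecture is now known to be false. We also obtain the rational homotopy of the Gross–Hopkins dual of the sphere. The proof uses the isomorphism between the Lubin–Tate and Drinfeld towers at all heights at once, and ends in a bar construction on the homology of general linear groups.

## 1. Introduction

### 1.1. Results

Fix a prime $p$. Let $\mathbb S$ be the $p$-local sphere and $L_n$ the localization at Johnson–Wilson theory $E(n)$. The spectra $L_n\mathbb S$ form the chromatic tower, whose limit is $\mathbb S$. Unlike the sphere, they have divisible homotopy: Ravenel [Rav84] found a copy of $\mathbb Q_p/\mathbb Z_p$ in $\pi_{-2}L_1\mathbb S$. Assuming Hopkins' chromatic splitting conjecture, Hovey [Hov] predicted the number and the degrees of such summands at every height; see also Morava [Mor]. This article proves the prediction.

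Write $[n]=\{1,\dots,n\}$, and put $d(J)=\sum_{i\in J}(2i-1)$ for $J\subseteq[n]$. Define polynomials $D_n(z)=\sum_k d_{n,k}z^k$ by

$$D_0=1,\qquad D_n=\sum_{\emptyset\ne J\subseteq[n]}z^{d(J)+1}D_{n-\max J}.\tag{1.1}$$

Thus $D_1=z^2$, $D_2=2z^4+z^5$ and $D_3=4z^6+3z^7+z^9+z^{10}$. There are $2^{m-1}$ subsets with maximum $m$, so $D_n(1)=3^{n-1}$ for $n\ge1$. We call a group *bounded* if it is killed by a power of $p$.

**Theorem A.** *For every prime $p$, every $n\ge1$ and every $k\in\mathbb Z$, there are a bounded group $B_{n,k}$ and an isomorphism*

$$\pi_{-k}L_n\mathbb S\cong\begin{cases}\mathbb Z_{(p)}\oplus B_{n,0},&k=0;\\ (\mathbb Q_p/\mathbb Z_p)^{d_{n,k}}\oplus B_{n,k},&k\neq0.\end{cases}$$

*In particular, $\pi_*L_n\mathbb S$ has exactly $3^{n-1}$ summands $\mathbb Q_p/\mathbb Z_p$, in degrees from $-2n$ to $-n^2-1$. For $n\ge2$ they all map to zero in $\pi_*L_{n-1}\mathbb S$.*

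This was known for $n\le2$ by explicit computation (see §2.1). Hovey's route to the general case is closed, since the splitting he assumed fails at $n=p=2$ [Bea] and at $n=3$ for every $p\ge5$ [OAI1]. The closest general result is the filtered splitting of [OAI2], which holds for $p>n+1$. It yields the $d_{n,k}$ as upper bounds, but leaves open whether the attaching maps cancel divisible classes. To our knowledge, the count was not known at general height for any prime.

Let $M_n\mathbb S$ be the fiber of $L_n\mathbb S\to L_{n-1}\mathbb S$. Its Brown–Comenetz dual $\mathbb I_n$ is the Gross–Hopkins dualizing object of the $K(n)$-local category.

**Theorem B.** *Let $n\ge2$ and $m_{n,k}=d_{n,k}+d_{n-1,k-1}$. Apart from bounded direct summands,*

$$\pi_{-k}M_n\mathbb S\cong(\mathbb Q_p/\mathbb Z_p)^{m_{n,k}},\qquad \pi_k\mathbb I_n\cong\mathbb Z_p^{m_{n,k}}.$$

*In particular, $\mathbb Q\otimes\pi_*\mathbb I_n$ has dimension $4\cdot3^{n-2}$ over $\mathbb Q_p$.*

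For comparison, Barthel, Schlank, Stapleton and Weinstein showed that $\mathbb Q\otimes\pi_*L_{K(n)}\mathbb S$ has dimension $2^n$ [BSSW2].

Both theorems reduce to a statement about the stack $\mathcal M_{\le n}$ of one-dimensional formal groups of height at most $n$ over $\mathbb Z_{(p)}$. Put

$$\widehat H_n^k=H^k\big(R\Gamma(\mathcal M_{\le n},\mathcal O)^\wedge_p\big)[1/p].$$

For a nonempty set $T=\{h_1<\dots<h_r\}$ of positive integers, let $P_T\subseteq\mathrm{GL}_{h_r}(\mathbb Z_p)$ be the automorphism group of the flag $\mathbb Z_p^{h_1}\subset\dots\subset\mathbb Z_p^{h_r}$. An inclusion $T\subseteq T'$ gives a restriction homomorphism $P_{T'}\to P_T$.

**Theorem C.** *For $n\ge1$ there is an isomorphism*

$$\widehat H^*_n\cong H^*\Big(\lim_{\emptyset\ne T\subseteq[n]}C^\bullet_{\mathrm{cts}}(P_T,\mathbb Q_p)\Big).$$

*The Poincaré polynomial of this graded vector space is $1+z^{-1}D_n(z)$. For $n\ge2$ and $k>0$, the restriction map $\widehat H^k_n\to\widehat H^k_{n-1}$ is zero.*

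### 1.2. Main ideas of the proof

We start from the idea with which [BSSW1] computes the algebraic Picard group. By the theorem of Faltings [Fal] and Scholze–Weinstein [SW], the generic fiber of the completed moduli stack of formal groups of height $h$ has two presentations:

$$[\mathrm{LT}_{h,\eta}/\mathbb G_h]\cong[\mathcal H^{h-1}/\mathrm{GL}_h(\mathbb Z_p)].\tag{1.2}$$

Here $\mathrm{LT}_h$ is Lubin–Tate space, $\mathbb G_h$ is the Morava stabilizer group, and $\mathcal H^{h-1}\subset\mathbb P^{h-1}$ is the complement of the $\mathbb Q_p$-rational hyperplanes. One computes on the right, where the action is linear.

The isomorphism (1.2) concerns a single height, whereas the divisible classes come from the way different heights are glued. We record the gluing in a cube of cosimplicial rings $R_T^\bullet$, and form their generic fibers $X(R_T^\bullet)$ with respect to the $p$-adic topology. For the Lubin–Tate ring, this adds to the open ball a boundary on which the height drops. The Hodge–Tate period map extends over the boundary and gives maps

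$$X(R_T^\bullet)\longrightarrow\mathcal P_T=[\mathbb P^{\min T-1}/P_T].$$

We do not need to understand these maps individually.

**Theorem D.** *The period maps induce an equivalence*

$$\lim_{\emptyset\ne T\subseteq[n]}R\Gamma_v(\mathcal P_T,\mathcal O)\xrightarrow{\ \sim\ }\lim_{\emptyset\ne T\subseteq[n]}R\Gamma_v(X(R_T^\bullet),\mathcal O).$$

This is checked over one point of projective space at a time. Over a point of Drinfeld's space it is (1.2). Over any other point, the vertices of each cube cancel in pairs.

A calculation in the manner of Tate [Tat] and Hyodo [Hyo] identifies the two sides of Theorem D with the two sides of Theorem C, each tensored with an exterior algebra on a class $\epsilon$ of degree one. We cancel this factor, as is done in [BSSW2]. What remains is a Tor computation over a ring with square-zero augmentation ideal.

Resolving the boundary of Drinfeld's space by rational flags goes back to Schneider–Stuhler [SS] and Orlik [Orl]. The bar construction of §5 is modeled on its use for general linear groups, as in [GKR]. Two-tower methods that compare different heights appear in [BMR+], [OAI1] and [OAI2], and the last two also use parabolic subgroups. Those papers work on strata in characteristic $p$, and our proofs do not depend on them.

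**Conventions.** Limits and $p$-completions of complexes are derived. We write $\operatorname{Tot}$ for totalization and $\operatorname{tfib}$ for the total fiber of a cube. Our cosimplicial complexes are uniformly bounded below, so $\operatorname{Tot}$ commutes with filtered colimits.

## 2. The $E(n)$-local sphere

This section recalls the origin of (1.1) and reduces Theorems A and B to Theorem C.

### 2.1. The prediction and the known cases

In the form recorded in [Hov, Conjecture 4.2], chromatic splitting identifies the fiber of $L_n(\mathbb S^\wedge_p)\to L_{K(n)}\mathbb S$ with

$$\bigvee_{\emptyset\ne J\subseteq[n]}\Sigma^{-d(J)-1}L_{n-\max J}(\mathbb S_p^\wedge).$$

Divisible summands are detected by maps out of $H\mathbb Q$, and $L_{K(n)}\mathbb S$ receives no nonzero map of this kind. This leads to (1.1). The prediction follows from earlier work in the cases below.

| $n$ | $p$ | Degrees of $\mathbb Q_p/\mathbb Z_p$ | Source |
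|---|---|---|---|
| $1$ | all | $-2$ | [Rav84] |
| $2$ | $\ge5$ | $-4,-4,-5$ | [SY], [Beh] |
| $2$ | $3$ | $-4,-4,-5$ | the splitting of [GHM] |
| $2$ | $2$ | $-4,-4,-5$ | the corrected splitting of [BGH] |

### 2.2. Charts and descent

For a formal group law over a $\mathbb Z_{(p)}$-algebra $B$, put $v_0=p$ and $I_h=(v_0,\dots,v_{h-1})$ as usual. The ideal $I_h$ depends only on the formal group, and so does $v_h\in B/I_h$ up to a unit. We call $B$ *Landweber exact* if $v_h$ is a nonzerodivisor on $B/I_h$ for all $h\ge0$. This is equivalent to flatness over the stack of formal groups; see [Goe].

**Definition 2.1.** A *chart of height $n$* is a ring

$$R=\mathbb Z_{(p)}[v_1,\dots,v_e][1/f],\qquad f=v_nv_{n+1}\cdots v_e\prod_{i=1}^e(1+v_i),\qquad e\ge n,$$

with the $p$-typical formal group law in which $v_i=0$ for $i>e$.

A chart is Landweber exact and has points of every height at most $n$. Hence $\operatorname{Spec}R\to\mathcal M_{\le n}$ is affine and faithfully flat. Write $\operatorname{Spec}R^\bullet$ for its Čech nerve, so that $R\Gamma(\mathcal M_{\le n},\mathcal O)=\operatorname{Tot}R^\bullet$. Each $R^k$ is flat over $R^0=R$, hence Landweber exact, and $I_{n+1}R^k=R^k$. If $n\ge2$, then $R[v_{n-1}^{-1}]$ is a chart of height $n-1$.

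The Adams spectral sequence based on the even periodic Landweber theory of $R$ has the form

$$E_2^{s,2t}=H^s(\mathcal M_{\le n},\omega^t)\Longrightarrow\pi_{2t-s}L_n\mathbb S.\tag{2.1}$$

From $E_2$ on it agrees with the one based on $E(n)$. By the theorem of Hopkins and Ravenel, it converges strongly and has a horizontal vanishing line on a finite page ([Rav92, Chapter 8], [HS, §5]).

Call two $\mathbb Z_{(p)}$-modules *isogenous* if they are isomorphic modulo the Serre class of bounded modules. Morphisms in the quotient category are given by $\operatorname{Hom}(-,-)[1/p]$.

**Lemma 2.2.** *The groups $\pi_{-k}L_n\mathbb S$ and $H^k(\mathcal M_{\le n},\mathcal O)$ are isogenous, compatibly with restriction from $n$ to $n-1$.*

*Proof.* Multiplication by $1+p$ is a natural automorphism of all formal groups over $\mathbb Z_{(p)}$-algebras. It therefore acts naturally on quasi-coherent sheaves, trivially on $\mathcal O$ and by $(1+p)^t$ on $\omega^t$. The two induced actions on $\operatorname{Ext}^s(\mathcal O,\omega^t)$ agree, so $E_2^{s,2t}$ is bounded for $t\ne0$.

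Every differential in (2.1) changes $t$. By the vanishing line, each stem involves only finitely many differentials and filtration quotients. This gives the isogeny. Compatibility follows from the map of spectral sequences induced by $R\to R[v_{n-1}^{-1}]$. ∎

### 2.3. A reduction of Theorems A and B

**Lemma 2.3.**

1. *A derived $p$-complete $\mathbb Z_p$-module $M$ with $\dim M[1/p]=r<\infty$ is isogenous to $\mathbb Z_p^r$.*
2. *A module isogenous to $\mathbb Z_{(p)}^b\oplus(\mathbb Q_p/\mathbb Z_p)^d$ is the direct sum of that module and a bounded one.*
3. *The module $\mathbb Q_p/\mathbb Z_p$ remains injective modulo bounded modules.*

*Proof.* For (1), choose a rational isomorphism $\mathbb Z_p^r\to M$. Its cokernel is derived complete and torsion, and such modules are bounded [Bha].

In (2), the torsion-free quotient has rank $b$ and embeds in $\mathbb Z_{(p)}^b$, so it is free and splits off. The torsion submodule receives a map from $(\mathbb Q_p/\mathbb Z_p)^d$ with finite kernel and bounded cokernel. The image is isomorphic to $(\mathbb Q_p/\mathbb Z_p)^d$, and it splits off because it is divisible.

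Part (3) holds because $\operatorname{Hom}(-,\mathbb Q_p/\mathbb Z_p)[1/p]$ is exact. ∎

*Proof of Theorems A and B, assuming Theorem C.* Rationally $\mathcal M_{\le n}$ is the classifying stack of the multiplicative group. Thus $H^0(\mathcal M_{\le n},\mathcal O)=R\cap\mathbb Q=\mathbb Z_{(p)}$, and $N=\tau^{\ge1}R\Gamma(\mathcal M_{\le n},\mathcal O)$ has torsion cohomology. It follows that $N\simeq(N_p^\wedge\otimes^{L}\mathbb Q_p/\mathbb Z_p)[-1]$, which gives natural exact sequences

$$0\to H^{k-1}(N^\wedge_p)\otimes\mathbb Q_p/\mathbb Z_p\to H^k(N)\to H^k(N^\wedge_p)[p^\infty]\to0.$$

By Theorem C and Lemma 2.3(1), $H^{k-1}(N_p^\wedge)$ is isogenous to $\mathbb Z_p^{d_{n,k}}$ for all $k$. So the left term is $(\mathbb Q_p/\mathbb Z_p)^{d_{n,k}}$ and the right term is bounded. Lemmas 2.2 and 2.3(2) now give the decomposition in Theorem A.

Let $n\ge2$. By the last assertion of Theorem C, the map $\pi_{-k}L_n\mathbb S\to\pi_{-k}L_{n-1}\mathbb S$ has bounded image for $k\ne0$. It therefore kills the divisible subgroup. For $k=0$ it has bounded kernel and cokernel.

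Modulo bounded groups, the long exact sequence of $M_n\mathbb S\to L_n\mathbb S\to L_{n-1}\mathbb S$ thus presents $\pi_{-k}M_n\mathbb S$ as an extension of $(\mathbb Q_p/\mathbb Z_p)^{d_{n,k}}$ by $(\mathbb Q_p/\mathbb Z_p)^{d_{n-1,k-1}}$. Parts (3) and (2) of Lemma 2.3 give the first formula of Theorem B. The second follows from $\pi_k\mathbb I_n=\operatorname{Hom}(\pi_{-k}M_n\mathbb S,\mathbb Q_p/\mathbb Z_p)$. ∎

**Remark 2.4.** Our method does not control the size of $B_{n,k}$. For $p>n+1$, its finiteness follows from two recent preprints. By [OAI3], the groups $\pi_kL_{K(n)}(\mathbb S/p)$ are finite. By [OAI2], $L_{n-1}L_{K(n)}(\mathbb S/p)$ is built from finitely many shifts of $L_m(\mathbb S/p)$ with $m<n$. Induction with the fracture square shows that $\pi_kL_n(\mathbb S/p)$ is finite, so $B_{n,k}/p$ and hence $B_{n,k}$ are finite.

## 3. The chromatic cube and its generic fiber

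We first express $R\Gamma(\mathcal M_{\le n},\mathcal O)^\wedge_p$ in terms of iterated completions of the rings $R^k$. We then recover these rings, after inverting $p$, from their generic fibers.

### 3.1. Iterated completions

For a Landweber exact ring $B$ and $h\ge1$, put

$$\lambda_hB=\lim_a\,(B/I_h^a)[v_h^{-1}].$$

This is functorial in $B$ and its formal group.

A *frame* of an $\mathbb F_p$-algebra $\bar B$ is a finite list of units $t_1,\dots,t_d$ such that every element is uniquely of the form $\sum_\alpha b_\alpha^pt^\alpha$, with $\alpha\in\{0,\dots,p-1\}^d$ and $b_\alpha\in\bar B$. The variables form a frame of a Laurent polynomial ring over $\mathbb F_p$. A frame remains a frame in every ind-étale $\bar B$-algebra, since the relative Frobenius is then an isomorphism. This applies in particular to localizations.

**Lemma 3.1.** *Let $B$ be Landweber exact and $B'=\lambda_hB$.*

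1. *The ring $B'$ is Landweber exact, $B'/I_h=(B/I_h)[v_h^{-1}]$, and $B'/I_m$ is $I_h$-adically complete for $0\le m\le h$. In particular, $B'$ is $p$-complete and $p$-torsion-free.*
2. *If $(B/I_h)[v_h^{-1}]$ has a frame, then so does $B'/I_m$ for $1\le m\le h$.*

*Proof.* (1) By regularity, the $I_h$-adic associated graded ring of $B[v_h^{-1}]$ is polynomial over $(B/I_h)[v_h^{-1}]$ on the symbols of $v_0,\dots,v_{h-1}$. Since $I_h$ is finitely generated, $B'$ is complete and has the same associated graded ring.

Suppose that $m<h$ and that $B'/I_m$ is complete, with associated graded ring polynomial on the symbols of $v_m,\dots,v_{h-1}$. Then the sequences

$$0\to B'/(I_m+I_h^a)\xrightarrow{v_m}B'/(I_m+I_h^{a+1})\to B'/(I_{m+1}+I_h^{a+1})\to0$$

are exact. Passing to the limit shows that $v_m$ is a nonzerodivisor on $B'/I_m$ and that the supposition holds for $m+1$. Finally, $v_h$ is a unit in $B'$.

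(2) We use descending induction on $m$. Let $m<h$. The ring $\bar B=B'/I_m$ is complete along the nonzerodivisor $x=v_m$. Lift a frame of $\bar B/x$ to units $t_i\in\bar B$, and consider the additive map

$$\bigoplus_{\alpha,\ 0\le i<p}\bar B\to\bar B,\qquad(b_{\alpha,i})\mapsto\sum b_{\alpha,i}^p\,t^\alpha x^i.$$

Filter the target by powers of $x$. In the summand indexed by $(\alpha,i)$, give $x^a\bar B$ filtration $pa+i$. On each graded piece we obtain the bijection that defines the frame of $\bar B/x$. By completeness, the map is bijective. A triangular substitution over $\mathbb F_p$ replaces $x^i$ by $(1+x)^i$, so $t_1,\dots,t_d,1+x$ is a frame. ∎

For $T=\{h_1<\dots<h_r\}$, put $B_T=\lambda_{h_1}\cdots\lambda_{h_r}B$, with $B_\emptyset=B$. The natural maps $\mathrm{id}\to\lambda_h$ make $T\mapsto B_T$ a commutative cube. The following is the algebraic form of chromatic fracture.

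**Proposition 3.2.** *If $B$ is Landweber exact and $I_{n+1}B=B$, then $B^\wedge_p\simeq\lim_{\emptyset\ne T\subseteq[n]}B_T$. Consequently, for a chart $R$ of height $n$,*

$$R\Gamma(\mathcal M_{\le n},\mathcal O)^\wedge_p\simeq\lim_{\emptyset\ne T\subseteq[n]}\operatorname{Tot}R_T^\bullet.$$

*Proof.* Let $Q_m=\operatorname{tfib}_{T\subseteq\{m,\dots,n\}}B_T/I_m$. Both sides of the first assertion are derived $p$-complete, so it suffices to show that $Q_1=0$.

We have $Q_{n+1}=B/I_{n+1}=0$. Suppose that $Q_{m+1}=0$, and put $Q'=\operatorname{tfib}_{T\subseteq\{m+1,\dots,n\}}B_T/I_m$. By Landweber exactness, the cone of $v_m$ on $Q'$ is $Q_{m+1}$. Hence $Q'\to Q'[v_m^{-1}]$ is an equivalence. Its fiber is $Q_m$ by Lemma 3.1(1). ∎

**Lemma 3.3.** *For a chart $R$ of height $n$ and $\emptyset\ne T\subseteq[n]$, each ring $R_T^k/p$ has a frame.*

*Proof.* Let $h=\max T$. The $(k+1)$-fold tensor power of $(R/I_h)[v_h^{-1}]$ over $\mathbb F_p$ has a frame, given by the elements $1+v_h,\dots,1+v_e$ of each factor. It carries $k+1$ formal groups of exact height $h$. The algebra $(R^k/I_h)[v_h^{-1}]$ classifies isomorphisms from the first of these to the others.

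By Lazard's theorem, isomorphisms between formal groups of exact height $h$ are classified by a union of finite étale algebras ([Goe, Theorem 5.23], [BSSW1, Lemma 3.1.1]). So $(R^k/I_h)[v_h^{-1}]$ has a frame. Now apply Lemma 3.1(2) once for each element of $T$, in decreasing order. ∎

### 3.2. Generic fibers

We work on the v-site of affinoid perfectoid spaces $U=\operatorname{Spa}(A,A^+)$ over $\mathbb Q_p$, with its sheaves $\mathcal O(U)=A$ and $\mathcal O^+(U)=A^+$. We identify a rigid space with its diamond. The following facts are taken from [Sch, §§7, 8, 11, 15].

- On an affinoid perfectoid space, the higher cohomology of $\mathcal O$ is zero, and that of $\mathcal O^+$ is almost zero.
- Every affinoid perfectoid space has a strictly totally disconnected cover. The connected components of such a cover have the form $\operatorname{Spa}(C,C^+)$, with $C$ algebraically closed.
- The diamond of a Tate Huber pair over $\mathbb Q_p$, or of a quasi-compact separated rigid space, is spatial. Spatial diamonds are stable under fiber products and under passage to torsors for profinite groups.

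In particular, a spatial diamond $Z$ has a hypercover by affinoid perfectoid spaces. Hence $R\Gamma_v(Z,\mathcal O^+)$ is derived $p$-complete, and inverting $p$ in it gives $R\Gamma_v(Z,\mathcal O)$.

For a $p$-complete, $p$-torsion-free ring $B$, define a v-sheaf by

$$X(B)(U)=\operatorname{Hom}_{\mathrm{Ring}}(B,A^\circ).$$

This is the spatial diamond of $(B[1/p],B^+)$, where $B$ has the $p$-adic topology and $B^+$ is the integral closure of $\mathbb Z_p+pB$.

Write $F(Z)=R\Gamma_v(Z,\mathcal O)$ for a v-stack $Z$, and totalize if $Z$ is simplicial. The logarithm of the cyclotomic character defines a class $\epsilon\in H^1(\operatorname{Spd}\mathbb Q_p,\mathcal O)$ with $\epsilon^2=0$. Multiplication by $\epsilon$ is a natural transformation $F[-1]\to F$. Call a map $f\colon K\to F(Z)$ an *$\epsilon$-equivalence* if

$$(f,\epsilon f)\colon K\oplus K[-1]\to F(Z)$$

is an equivalence. This condition passes to limits of diagrams.

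**Proposition 3.4.** *Let $B$ be $p$-complete and $p$-torsion-free, and suppose that $B/p$ has a frame. Then the natural map $B[1/p]\to F(X(B))$ is an $\epsilon$-equivalence.*

*Proof.* Lift a frame to units $t_1,\dots,t_d\in B$, and let $L$ be the completion of $\mathbb Q_p(\mu_{p^\infty})$. Adjoin roots formally to form

$$B_\infty=\big(B[t_1^{1/p^\infty},\dots,t_d^{1/p^\infty}]\otimes_{\mathbb Z_p}\mathcal O_L\big)^\wedge_p.$$

By the definition of a frame, $(B/p)[t^{1/p^\infty}]$ is the perfection of $B/p$. So $B_\infty$ is flat over $\mathcal O_L$, and $B_\infty/p$ is the base change of a perfect ring to $\mathcal O_L/p$. Hence $B_\infty[1/p]$ is perfectoid. The map $X(B_\infty)\to X(B)$ is a torsor for $\Gamma=\mathbb Z_p(1)^d\rtimes\mathbb Z_p^\times$, and therefore

$$F(X(B))\simeq R\Gamma_{\mathrm{cts}}(\Gamma,B_\infty)[1/p].$$

As a $\Gamma$-module, $B_\infty=B\widehat\otimes_{\mathbb Z_p}M$, where the action on $B$ is trivial and

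$$M=\widehat{\bigoplus}_{\alpha}\,\mathcal O_L\,t^\alpha,\qquad\alpha\in(\mathbb Z[1/p]\cap[0,1))^d.$$

Comparing cochains modulo $p$ gives $R\Gamma_{\mathrm{cts}}(\Gamma,B_\infty)\simeq B\widehat\otimes R\Gamma_{\mathrm{cts}}(\Gamma,M)$.

Group the indices $\alpha\ne0$ according to their first nonzero coordinate $i$. If $\gamma_i$ generates the $i$th copy of $\mathbb Z_p(1)$, then $\gamma_i-1$ acts on each summand of the $i$th group by $\zeta-1$, for some $1\neq\zeta\in\mu_{p^\infty}$. This element divides $p$. So the indices $\alpha\ne0$ contribute nothing after inverting $p$.

For $\alpha=0$ we have $H^j(\mathbb Z_p(1)^d,L)=L(-j)^{\binom dj}$. By [Tat, §3.1], the cohomology $H^*_{\mathrm{cts}}(\mathbb Z_p^\times,L(-j))$ vanishes for $j\ne0$, and has $\mathbb Q_p$-basis $1,\epsilon$ for $j=0$.

Thus the cone of $(1,\epsilon)\colon\mathbb Z_p\oplus\mathbb Z_p[-1]\to R\Gamma_{\mathrm{cts}}(\Gamma,M)$ is rationally zero. It is derived complete, so its cohomology groups are bounded by Lemma 2.3(1). They remain bounded after tensoring with the flat module $B$, and completion then changes nothing. Inverting $p$ proves the proposition. ∎

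## 4. The comparison of cubes

In this section we construct the period maps and prove Theorem D. Fix a chart $R$ of height $n$.

### 4.1. The period maps

Call a ring $B$ with a formal group law *$h$-complete* if it is $I_h$-adically complete and $v_h$ is a unit. By Weierstrass preparation, $B[[x]]/([p^a](x))$ is then free on $1,x,\dots,x^{p^{ah}-1}$. These algebras define a $p$-divisible group $G_h$ over $B$ of height $h$, whose Lie algebra is that of the formal group.

Suppose that $B\to B'$ maps an $h$-complete ring to an $m$-complete ring, with $m\le h$. The maps

$$B'\otimes_BB[[x]]/([p^a](x))\to B'[[x]]/([p^a](x))$$

are surjective. They define a closed immersion

$$G_m\hookrightarrow G_h\otimes_BB',\tag{4.1}$$

which is an isomorphism on Lie algebras. It is an isomorphism if $m=h$.

Now let $G$ be a one-dimensional $p$-divisible group over $A^\circ$. Its Tate module $V$ is a $\mathbb Z_p$-local system on $U=\operatorname{Spa}(A,A^+)$. Sections of $V^\vee(1)$ are homomorphisms $G\to\mu_{p^\infty}$, and differentiating them gives a natural map

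$$\operatorname{Lie}G\otimes\mathcal O(1)\to V\otimes\mathcal O.$$

At each geometric point this is the first map of the Hodge–Tate exact sequence, so it is injective there [SW, Theorem B]. Its image is therefore a line subbundle $\ell$, the *Hodge–Tate line*. By naturality, (4.1) identifies the Hodge–Tate lines of its source and target.

For $T=\{h_1<\dots<h_r\}$, let $\mathcal P_T$ be the v-stack classifying:

- a flag $V_{h_1}\subset\dots\subset V_{h_r}$ of $\mathbb Z_p$-local systems, with $V_h$ of rank $h$ and each inclusion locally split;
- a line subbundle $\ell\subset V_{h_1}\otimes\mathcal O$.

Thus $\mathcal P_T=[\mathbb P^{h_1-1}/P_T]$. Forgetting members of the flag gives maps $\mathcal P_{T'}\to\mathcal P_T$ for $T\subseteq T'$.

For each $h\in T$, the ring $R_T^k$ is an algebra over the $h$-complete ring $R^k_{T\cap\{h,\dots,n\}}$. By (4.1), it carries a flag $G_{h_1}\subset\dots\subset G_{h_r}$ of $p$-divisible groups. The inclusions of their Tate modules are injective modulo $p$, hence locally split. Together with the common Hodge–Tate line, they define the *period map*

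$$\pi_T\colon X(R_T^k)\to\mathcal P_T.$$

The construction does not depend on the coordinate $x$, and it commutes with base change. So the maps $\pi_T$ are compatible with the simplicial structure and with inclusions $T\subseteq T'$.

### 4.2. The Lubin–Tate and Drinfeld towers

Let $\mathfrak M_h$ be the v-stack associated with the following prestack. Its value on $U$ is the groupoid of formal groups over $A^\circ$ for which $I_h$ is topologically nilpotent and $I_{h+1}$ is the unit ideal.

**Theorem 4.1** ([SW, §7], in the form of [BSSW1, Theorem 3.6.1]). *The universal deformation defines a $\mathbb G_h$-torsor $\mathrm{LT}_{h,\eta}\to\mathfrak M_h$. The Tate module and the Hodge–Tate line of $G_h$ identify $\mathfrak M_h$ with the open substack $[\mathcal H^{h-1}/\mathrm{GL}_h(\mathbb Z_p)]$ of $\mathcal P_{\{h\}}$.*

In [BSSW1] the stack is defined with $A^+$ in place of $A^\circ$. The two versions agree. Indeed, by the uniformization [BSSW1, Proposition 3.1.2], both are the quotient by $\mathbb G_h$ of the sheaf $U\mapsto\mathrm{LT}_h(A^+)=\mathrm{LT}_h(A^\circ)$.

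Let $C/\mathbb Q_p$ be complete and algebraically closed. For a finite free $\mathbb Z_p$-module $V$ and a line $\ell\subset V\otimes C$, let $\langle\ell\rangle$ be the smallest direct summand of $V$ such that $\ell\subset\langle\ell\rangle\otimes C$. It is unchanged by extension of $C$.

**Lemma 4.2.** *Let $R_T^k\to\mathcal O_C$ be a ring map, and let $m$ be the height of the induced formal group over the residue field. Then $m\le\min T$, and $\langle\ell\rangle\subseteq V_{\max T}$ has rank $m$.*

*Proof.* The inequality holds because $v_{\min T}$ is a unit in $R_T^k$. The formal group over $\mathcal O_C$ is a point of $\mathfrak M_m$, and in particular $\mathcal O_C$ is $m$-complete. By (4.1), the Tate module of $G_m$ is a direct summand of $V_{\max T}$ of rank $m$, with the same Hodge–Tate line. By Theorem 4.1, this line lies in no rational hyperplane of that summand. ∎

### 4.3. The fibers of the period maps

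Fix $1\le h\le n$ and put $\mathcal P=\mathcal P_{\{h\}}$. In this subsection $T$ ranges over the $(h-1)$-dimensional cube of subsets with $\max T=h$. All the stacks $\mathcal P_T$ and $X(R_T^k)$ lie over $\mathcal P$, and a subscript $Y$ denotes base change along a map $Y\to\mathcal P$. For $\mathcal F=\mathcal O$ or $\mathcal O^+$, let $Q(Y,\mathcal F)$ be the cone of

$$\operatorname{tfib}_T R\Gamma_v(\mathcal P_{T,Y},\mathcal F)\longrightarrow\operatorname{tfib}_T\operatorname{Tot}R\Gamma_v(X(R_T^\bullet)_Y,\mathcal F).\tag{4.2}$$

**Proposition 4.3.** *If $Y=\operatorname{Spa}(C,C^+)$ with $C$ algebraically closed, then $Q(Y,\mathcal O^+)=0$.*

*Proof.* Let $(V,\ell)$ be the pair classified by $Y$, and let $m$ be the rank of $\langle\ell\rangle$. Let $Z_T$ denote either $\mathcal P_{T,Y}$ or $X(R_T^k)_Y$. We claim:

(i) if $\min T<m$, then $Z_T$ is empty;

(ii) if $\min T>m$, then $Z_{T\cup\{m\}}\to Z_T$ is an isomorphism.

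A point of $\mathcal P_{T,Y}$ is a family of flags in $V$ whose members all contain $\langle\ell\rangle$. Such a flag has no member of rank less than $m$. If all its members have rank greater than $m$, it has exactly one extension by a member of rank $m$, namely $\langle\ell\rangle$. This proves the claims for $\mathcal P_{T,Y}$.

A $U$-point of $X(R_T^k)_Y$ is a ring map $x\colon R_T^k\to A^\circ$, together with an identification of its period with the pullback of $(V,\ell)$. Lemma 4.2 gives (i). It also shows that, at every rank-one point of $U$,

$$|v_i|<1\quad(i<m),\qquad|v_m|=1.$$

The Berkovich spectrum of $A$ is compact. So $x(I_m)$ is topologically nilpotent, and $x(v_m)$ is a unit in $A^\circ$. Each reduction of $x$ modulo a power of $p$ thus factors through some $(R_T^k/I_m^a)[v_m^{-1}]$. Since $A^\circ$ is $p$-complete, $x$ extends uniquely to $\lambda_mR_T^k$. This proves (ii).

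Suppose that $m<h$. If $m\notin T$, then $Z_{T\cup\{m\}}\to Z_T$ is an isomorphism, either by (ii) or because both sides are empty. So both cubes in (4.2) are constant in the direction $m$, and both total fibers vanish.

Suppose that $m=h$. By (i), only $T=\{h\}$ contributes. By Theorem 4.1, the map $Y\to\mathcal P$ factors through $\mathfrak M_h$. Let $X_k^\circ\subset X(R^k_{\{h\}})$ be the subsheaf on which $I_h$ is topologically nilpotent. The argument for (ii) shows that $X(R^k_{\{h\}})_Y$ maps into $X_k^\circ$. Since $\mathfrak M_h$ is a substack of $\mathcal P$, we get

$$X(R^k_{\{h\}})_Y=X_k^\circ\times_{\mathfrak M_h}Y.$$

The points of $X_k^\circ$ are exactly the maps $R^k\to A^\circ$ whose formal group satisfies the conditions defining $\mathfrak M_h$. As $\operatorname{Spec}R^\bullet$ is a Čech nerve and stackification preserves fiber products, $X_\bullet^\circ$ is the Čech nerve of $X_0^\circ\to\mathfrak M_h$.

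This last map is surjective. Indeed, choose $c\in\overline{\mathbb F}_p\setminus\{0,-1\}$ and define

$$R\to W(\overline{\mathbb F}_p)[[u_1,\dots,u_{h-1}]],\qquad v_i\mapsto\begin{cases}u_i,&i<h;\\ [c],&h\le i\le e.\end{cases}$$

The induced formal group is a universal deformation of height $h$ [LT]. So the surjection $\mathrm{LT}_{h,\eta}\to\mathfrak M_h$ factors through $X_0^\circ$.

Hence $X(R_{\{h\}}^\bullet)_Y$ is the Čech nerve of a v-cover of $Y$, and (4.2) is an equivalence by descent. ∎

**Proposition 4.4.** *We have $Q(\mathcal P,\mathcal O)=0$.*

*Proof.* The functor $Q(-,\mathcal O)$ computes the derived sections of a bounded-below complex of v-sheaves on $\mathcal P$. It therefore suffices to show that $Q(Y,\mathcal O)=0$ when $Y$ is strictly totally disconnected, lies over $\mathbb C_p$, and maps to $\mathcal P$ through $\mathbb P^{h-1}$. Almost mathematics will refer to the maximal ideal of $\mathcal O_{\mathbb C_p}$.

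All the spaces in (4.2) are then spatial diamonds. To see this, first pull back to $\mathbb P^{h-1}$. The space $X(R_T^k)$ is replaced by a $\mathrm{GL}_h(\mathbb Z_p)$-torsor over it. The stack $\mathcal P_T$ is replaced by $\mathrm{GL}_h(\mathbb Z_p)\times^{P_T}\mathbb P^{\min T-1}$, which is isomorphic to the product of a profinite set and a projective space. Both are spatial, and so are their fiber products with $Y$ over $\mathbb P^{h-1}$. In particular, $Q(Y,\mathcal O^+)$ is derived $p$-complete and $Q(Y,\mathcal O)=Q(Y,\mathcal O^+)[1/p]$.

Let $S$ be the profinite set $\pi_0Y$, and let $s\in S$. For a spatial diamond $Z$ over $Y$, consider the map

$$\operatorname*{colim}_{S'\ni s}R\Gamma_v(Z_{S'},\mathcal O^+)/p\longrightarrow R\Gamma_v(Z_s,\mathcal O^+)/p,$$

where $S'$ runs over the clopen neighborhoods of $s$. It is an almost isomorphism. For $Z$ affinoid perfectoid, this follows from almost acyclicity, because $\mathcal O^+(Z_s)$ is the completed colimit of the rings $\mathcal O^+(Z_{S'})$. The general case follows by choosing a hypercover.

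Each group $H^i(Q(Y,\mathcal O^+)/p)$ is a module over the locally constant functions on $S$. By the previous paragraph, its stalk at $s$ is almost isomorphic to $H^i(Q(Y_s,\mathcal O^+)/p)$, which vanishes by Proposition 4.3. So $Q(Y,\mathcal O^+)/p$ is almost zero.

Almost zero modules are closed under extensions, $\lim$ and $\lim^1$. By derived completeness, $Q(Y,\mathcal O^+)$ is almost zero. It therefore vanishes after inverting $p$. ∎

### 4.4. Proof of Theorem D

For any diagram $K(T)$ of complexes, the fiber of

$$\lim_{\emptyset\ne T\subseteq[h]}K(T)\longrightarrow\lim_{\emptyset\ne T\subseteq[h-1]}K(T)$$

is the total fiber of $K$ over the cube of subsets with $\max T=h$. By Proposition 4.4, the period maps induce equivalences on these fibers for $1\le h\le n$. The theorem follows by induction on $h$. ∎

## 5. The cohomology of the flag stacks

It remains to compute the left side of Theorem D. We first reduce it to the cohomology of the groups $P_T$, and then evaluate the limit over $T$.

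### 5.1. Reduction to group cohomology

The stack $\mathcal P_T$ is the colimit of the simplicial diamond $P_T^\bullet\times\mathbb P^{\min T-1}$. These presentations are compatible as $T$ varies, through the restriction homomorphisms and the standard linear embeddings. Pulling back functions from $P_T^\bullet$ thus gives a map of diagrams

$$C^\bullet_{\mathrm{cts}}(P_T,\mathbb Q_p)\to F(\mathcal P_T).\tag{5.1}$$

**Proposition 5.1.** *The map (5.1) is an $\epsilon$-equivalence.*

*Proof.* It suffices to treat $C(S,\mathbb Q_p)\to F(S\times\mathbb P^d)$ for a profinite set $S$.

The affine line is covered by the loci where $x$ or $1+x$ is invertible. So $\mathbb P^d_{\mathbb Z_p}$ has a finite open cover by split tori. For a finite intersection $W$ of members of this cover, put $B_W=C(S,\mathbb Z_p)\widehat\otimes\mathcal O(W)$. The ring $B_W/p$ is ind-étale over a Laurent polynomial ring, so Proposition 3.4 applies to $B_W$.

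The $X(B_W)$ are subsheaves of $S\times\mathbb P^d$. They cover it, and their formation commutes with intersections. Hence the Čech complex of the rings $B_W[1/p]$ maps to $F(S\times\mathbb P^d)$ by an $\epsilon$-equivalence. This Čech complex resolves $C(S,\mathbb Q_p)$, because $R\Gamma(\mathbb P^d_{\mathbb Z_p},\mathcal O)=\mathbb Z_p$. ∎

### 5.2. A formality result

Consider the alternating forms on $\mathfrak{gl}_m(\mathbb Q_p)$ given by

$$\tau_i(y_1,\dots,y_{2i-1})=\sum_\sigma\operatorname{sgn}(\sigma)\operatorname{tr}(y_{\sigma(1)}\cdots y_{\sigma(2i-1)}).$$

Classically, the invariant forms make up the exterior algebra $\Phi_m=\Lambda(\tau_1,\dots,\tau_m)$. They are closed and map isomorphically onto $H^*(\mathfrak{gl}_m)$. Moreover, $\tau_i=0$ for $i>m$ by the Amitsur–Levitzki identity; see [Kos].

On block upper triangular matrices, $\tau_i$ is the sum of the forms $\tau_i$ of the diagonal blocks. Restriction to such matrices therefore defines ring maps

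$$\Delta\colon\Phi_{a+b}\to\Phi_a\otimes\Phi_b,\qquad\tau_i\mapsto\tau_i\otimes1+1\otimes\tau_i.$$

For $T=\{h_1<\dots<h_r\}$, put

$$\Phi_T=\Phi_{h_1}\otimes\Phi_{h_2-h_1}\otimes\dots\otimes\Phi_{h_r-h_{r-1}},\qquad\Phi_\emptyset=\mathbb Q_p,$$

with zero differential. These complexes form a cube. Inserting an element below $\max T$ acts by $\Delta$ on the appropriate factor, and inserting a new maximum acts by $y\mapsto y\otimes1$.

**Lemma 5.2.** *On nonempty $T$, the diagrams $C^\bullet_{\mathrm{cts}}(P_T,\mathbb Q_p)$ and $\Phi_T$ are connected by natural quasi-isomorphisms.*

*Proof.* Let $\mathfrak p_T$ be the Lie algebra of $P_T$. We use the zigzag

$$C^\bullet_{\mathrm{cts}}(P_T,\mathbb Q_p)\longleftarrow C^\bullet_{\mathrm{la}}(P_T,\mathbb Q_p)\longrightarrow\Lambda^\bullet\mathfrak p_T^*\longleftarrow\Phi_T.$$

The first map is the inclusion of locally analytic cochains, and the second is differentiation at the identity. Both are natural in the group. Both are quasi-isomorphisms for the $\mathbb Z_p$-points of a smooth group scheme with connected generic fiber ([Laz, V.2.3.10], [HKN, Theorem 4.3.1]).

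The third map pulls back forms from the Levi quotient $\mathfrak l_T$. It is natural in $T$ by the block formula for $\tau_i$. Choose a block scalar matrix that acts on the nilradical of $\mathfrak p_T$ with positive integer weights. It acts semisimply on $\Lambda^\bullet\mathfrak p_T^*$ and by zero on cohomology. So the cohomology is that of the weight-zero subcomplex $\Lambda^\bullet\mathfrak l_T^*$, which is $\Phi_T$. ∎

### 5.3. The bar construction

Put $K_n=\operatorname{tfib}_{T\subseteq[n]}\Phi_T$. This is the complex $\bigoplus_T\Phi_T[-|T|]$ with the alternating Čech differential.

**Proposition 5.3.** *The Poincaré polynomial of $H^*(K_n)$ is $D_n(z)$. The projection $K_n\to K_{n-1}$ is zero on cohomology.*

*Proof.* The duals of the maps $\Delta$ make $\mathcal A=\bigoplus_{m\ge0}\Phi_m^*$ an algebra, graded by degree and by the weight $m$. Each $\Phi_m$ is a quotient of the Hopf algebra $\Lambda(\tau_1,\tau_2,\dots)$ on primitive generators. The graded dual of this Hopf algebra is $\Lambda(x_1,x_2,\dots)$, with $x_i$ of degree $2i-1$. Hence

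$$\mathcal A=\bigoplus_{m\ge0}\Lambda(x_1,\dots,x_m)\,t^m\ \subset\ \Lambda(x_1,x_2,\dots)[t],$$

where $t$ is central, of degree $0$ and weight $1$. Setting all $x_i$ to zero makes $\mathbb Q_p[t]$ an $\mathcal A$-module. We let $\mathcal A$ act on $\mathbb Q_p$ through its weight-zero quotient.

Identify $\Phi_T^*$ with

$$\mathcal A_{h_1}\otimes\mathcal A_{h_2-h_1}\otimes\dots\otimes\mathcal A_{h_r-h_{r-1}}\otimes\mathbb Q_p\,t^{n-h_r}.$$

Deleting $h_j$ for $j<r$ multiplies two adjacent factors. Deleting $h_r$ lets the last factor of $\mathcal A$ act on $\mathbb Q_p[t]$. So the dual of $K_n$ is the weight $n$ part of the normalized bar complex computing

$$\operatorname{Tor}^{\mathcal A}_*(\mathbb Q_p,\mathbb Q_p[t]).$$

The dual of $K_n\to K_{n-1}$ is induced by multiplication by $t$ on $\mathbb Q_p[t]$. It is zero on Tor, because $t$ is central and acts by zero on $\mathbb Q_p$. This proves the second assertion.

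The element $t$ is a nonzerodivisor on both $\mathcal A$ and $\mathbb Q_p[t]$. A free resolution of $\mathbb Q_p[t]$ therefore reduces modulo $t$ to a free resolution of $\mathbb Q_p$ over $\mathcal A/t$, and

$$\operatorname{Tor}^{\mathcal A}_*(\mathbb Q_p,\mathbb Q_p[t])\cong\operatorname{Tor}^{\mathcal A/t}_*(\mathbb Q_p,\mathbb Q_p).$$

The augmentation ideal $\mathfrak a$ of $\mathcal A/t$ has a basis consisting of the elements $e_J=t^{\max J}\prod_{i\in J}x_i$, for $J$ finite and nonempty. Since

$$\max J+\max J'>\max(J\cup J'),$$

every product $e_Je_{J'}$ lies in $t\mathcal A$. Thus $\mathfrak a^2=0$. The normalized bar complex of $\mathcal A/t$ consequently has zero differential, and $\operatorname{Tor}_r=\mathfrak a^{\otimes r}$.

It follows that $H^*(K_n)$ has a basis indexed by the sequences $(J_1,\dots,J_r)$ of nonempty sets with $\sum_j\max J_j=n$. Such a sequence lies in degree $\sum_j(d(J_j)+1)$. Sorting the sequences by $J_1$ gives the recursion (1.1). ∎

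### 5.4. Proof of Theorem C

Choose a chart $R$ of height $n$, and put

$$F_n=\lim_{\emptyset\ne T\subseteq[n]}F(X(R_T^\bullet)),\qquad Y_n=\lim_{\emptyset\ne T\subseteq[n]}C^\bullet_{\mathrm{cts}}(P_T,\mathbb Q_p).$$

We have constructed maps

$$R\Gamma(\mathcal M_{\le n},\mathcal O)^\wedge_p[1/p]\longrightarrow F_n\longleftarrow Y_n.$$

The first is an $\epsilon$-equivalence by Proposition 3.2, Lemma 3.3 and Proposition 3.4. The second is an $\epsilon$-equivalence by Proposition 5.1 and Theorem D. Since $\epsilon^2=0$, they induce isomorphisms

$$\widehat H_n^*\xrightarrow{\ \sim\ }H^*(F_n)/\epsilon H^*(F_n)\xleftarrow{\ \sim\ }H^*(Y_n).$$

For $n\ge2$, all these maps commute with passing to the chart $R[v_{n-1}^{-1}]$ and restricting to subsets of $[n-1]$. So the isomorphisms are compatible with restriction from $n$ to $n-1$.

By Lemma 5.2, there are compatible fiber sequences $K_n\to\mathbb Q_p\to Y_n$. The cohomology of $K_n$ lies in degrees at least $2n\ge2$. Hence $H^0(Y_n)=\mathbb Q_p$, and $H^k(Y_n)\cong H^{k+1}(K_n)$ for $k>0$. Proposition 5.3 now gives both the Poincaré polynomial and the vanishing of the restriction maps. This proves Theorem C, and by §2.3 it completes the proofs of Theorems A and B. ∎
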